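\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\dist}{dist}

\title{Periodic Groups of Volume Preserving Homeomorphisms\\ are not always Locally Finite}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that for $m\ge2$, large odd $n$ and $d\ge12$, the infinite free Burnside group $B(m,n)$ acts faithfully on the sphere $S^d$ by homeomorphisms preserving Lebesgue measure. In fact, every essentially free probability measure preserving action of $B(m,n)$ is isomorphic to such an action. Thus the Burnside problem of Ghys and Farb has a negative answer in its volume preserving form, even for ergodic actions of groups of finite exponent.
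\end{abstract}

\section{Introduction}
A classical theorem of Schur \cite{Schur} states that a finitely generated subgroup of $GL(d,\C)$ is finite if each of its elements has finite order.

A group all of whose elements have finite order is called \emph{periodic}. The \emph{free Burnside group} $B(m,n)$ is the quotient of the free group of rank $m$ by the subgroup generated by all $n$th powers. It is infinite when $m\ge2$ and $n$ is a large odd number, by the theorem of Novikov and Adian (see \cite{Olshanskii}).

Ghys and Farb asked whether Schur's theorem remains true for groups of transformations of a compact connected manifold, see \cite[Question 13.2]{Fisher} and \cite[Question 1.2]{HKR}. Much of the work on this question concerns the conservative case, in which the group preserves a measure, and there the known answers are positive. Rebelo and Silva \cite{RS} treated symplectomorphisms of certain $4$-manifolds. Guelman and Liousse \cite{GL} proved that a finitely generated periodic group of homeomorphisms of $T^2$ preserving a probability measure is finite. Hurtado, Kocsard and Rodr\'iguez Hertz \cite{HKR} extended this to tori of all dimensions, and proved finiteness for finitely generated groups of finite exponent acting on $S^2$ by area preserving diffeomorphisms. For related results without an invariant measure, see \cite{Chen}, \cite{Seo}.

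We show that the answer in the conservative case is negative. By a \emph{free measured action} we mean an essentially free measure preserving action on a standard probability space.

\begin{thm}\label{main}
Let $m\ge2$, let $n$ be a sufficiently large odd number, and let $d\ge12$. Every free measured action of $B(m,n)$ is isomorphic to an action on $S^d$ by homeomorphisms preserving the normalized Lebesgue measure. In particular, the group of volume preserving homeomorphisms of $S^d$ has an infinite finitely generated subgroup of exponent $n$ which acts ergodically.
\end{thm}

The same proof gives a realization theorem for torsion-free groups. It applies, for instance, to the torsion-free lattices of $SL(r,\R)$.

\begin{thm}\label{tf}
If an infinite finitely generated group acts freely and properly on $\R^k$, then each of its free measured actions is isomorphic to an action on $S^d$ by homeomorphisms preserving the normalized Lebesgue measure, for every $d\ge2k+4$.
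\end{thm}

The difficulty in both theorems is the invariant volume. Any proper action on $\R^k$ extends to $S^k$, but the only invariant probability measure of the extension is the Dirac mass at infinity. Nor can one average, since the groups need not be amenable.

Our first step resembles the idea by which Csik\'os, Pyber and Szab\'o \cite{CPS}, following Zarhin \cite{Zarhin}, showed that Jordan's theorem fails for diffeomorphism groups. One lets the group act on a twisted line bundle, and then identifies the total space with a standard manifold by forgetting the action. In section 2 we construct such a bundle for $B(m,n)$. Its twisting makes room for a free action on a Cantor set in the fibers.

In section 3 we degenerate the resulting action so that the Cantor set itself becomes an invariant subset of a Euclidean space. In section 4 we spread its measure over the sphere by successive conjugations, in the manner of Anosov and Katok \cite{AK}, and prove the theorems. For a single transformation, realization results of this kind are due to Lind and Thouvenot \cite{LT} and to B\'eguin, Crovisier and Le Roux \cite{BCL}.

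Our actions have a global fixed point, so those of Theorem \ref{main} cannot be made $C^1$: apply Schur's theorem to the derivatives at that point. The problem for diffeomorphisms is not settled here, and we do not claim that the dimension $12$ is optimal.

\section{An equivariant line bundle over a Euclidean space}
Write $B=B(m,n)=F/N$, where $F$ is free of rank $m$. We need the following consequence of the asphericity of Ol'shanskii's presentation.

\begin{thm}[Ol'shanskii, \S\S18, 19 and 32 in \cite{Olshanskii}; see also \cite{AO}]\label{olsh}
For $m\ge2$ and sufficiently large odd $n$, the group $B$ is infinite, and $N$ is the normal closure of a sequence of words $A_1^n,A_2^n,\dots$ with the following properties.
\begin{itemize}
\item[(i)] The image of $A_j$ in $B$ generates a cyclic subgroup $C_j$ of order $n$.
\item[(ii)] The homomorphism of $\Z B$-modules $\bigoplus_j\Z[B/C_j]\to N/[N,N]$ that sends the coset $C_j$ to the class of $A_j^n$ is an isomorphism.
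\end{itemize}
\end{thm}

We thicken this presentation by the usual handle construction. Let $H$ be an orientable $3$-dimensional handlebody with $\pi_1(H)=F$, and let $V\to H\times\R$ be the regular covering with group $B$. Then $V$ is homotopy equivalent to the Cayley graph of $B$. Represent the conjugacy class of $A_j$ by a smoothly embedded circle in the $3$-manifold $\partial H\times(j,j+1)$, and take a closed tubular neighborhood of it there. The preimage of this solid torus in $V$ consists of solid tori indexed by $B/C_j$. One of them has stabilizer $C_j$, and can be identified with $S^1\times D^2$ so that
$$
A_j(u,w)=(\zeta u,w),\qquad \zeta=e^{2\pi i/n}.
$$
The same formula defines an action of $C_j$ on $D^2\times D^2$. Attach the $2$-handles $B\times_{C_j}(D^2\times D^2)$ to $V$ for all $j$. The attaching regions form a disjoint, locally finite family, so we obtain a smoothable $4$-manifold $W$ with boundary, on which $B$ acts properly. Put $X=\operatorname{int}W\times\R$, with the trivial action on the second factor.

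\begin{prop}\label{base}
The manifold $X$ is homeomorphic to $\R^5$. The action of $B$ on it is proper, and the points with trivial stabilizer are dense.
\end{prop}
\begin{proof}
Up to homotopy, $W$ is the Cayley graph with one $2$-cell for each coset $\gamma C_j$, attached along the loop that starts at $\gamma$ and reads $A_j^n$. It is simply connected because the words $A_j^n$ normally generate $N$. The first homology group of the Cayley graph is $N/[N,N]$, so $H_2(W)=0$ by Theorem \ref{olsh}(ii). Hence $W$ is contractible. By Stallings \cite{Stallings}, a product of two contractible open PL manifolds of positive dimension is a Euclidean space if its dimension is at least $5$. Finally, the points of $W$ with nontrivial stabilizer lie on the translates of the discs $\{0\}\times D^2$.
\end{proof}

Define a $B$-equivariant complex line bundle $L$ over $W$ as follows. Over $V$ it is $V\times\C$, with the trivial action on $\C$. Over the $j$th handle it is $D^2\times D^2\times\C$, with
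$$
A_j(u,w,c)=(\zeta u,w,\zeta c).
$$
Over $S^1\times D^2$ we glue the second piece to the first by the $C_j$-invariant fiber coordinate $u^{-1}c$, and we extend the construction to the other handles by equivariance. Since $W$ is contractible, $L$ becomes trivial when the action is forgotten.

Let a group $\Gamma$ act on spaces $X$ and $Z$. By a \emph{fiberwise embedding of rank $l$} of $Z$ over $X$ we mean a continuous equivariant injection $f\colon X\times Z\to E$, commuting with the projections to $X$, where $E$ is a real $\Gamma$-vector bundle of rank $l$ over $X$.

\begin{prop}\label{fiber}
Every free measured action of $B$ is isomorphic to a continuous action on a totally disconnected compact metrizable space $Z$, with an invariant probability measure, such that $Z$ has a fiberwise embedding of rank $4$ over $X$.
\end{prop}
\begin{proof}
Each finite group $C_j$ has a measurable fundamental domain in the given probability space. Choose a countable, dense, $B$-invariant subalgebra of the measure algebra that contains these domains, and let $Z$ be its Stone space with the induced measure. The action on $Z$ is isomorphic to the given one, and $C_j$ has a clopen fundamental domain $Z_j\subset Z$. Fix an embedding $\iota\colon Z\to[1,2]$. The formula
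$$
\chi_j(A_j^az)=\zeta^a\iota(z)\qquad(z\in Z_j)
$$
defines a continuous injection $\chi_j\colon Z\to\C$ with $\chi_j(A_jz)=\zeta\chi_j(z)$.

Cover $H$ by two open sets with simply connected components, namely neighborhoods of the $0$-handle and of the union of the $1$-handles. They give invariant open sets $V_0,V_1$ covering $V$, where $V_i$ is the disjoint union of the translates $\gamma\Omega_i$, $\gamma\in B$, of an open set $\Omega_i$. Take an invariant partition of unity $\rho_0,\rho_1$ subordinate to this cover, and put
\begin{equation}\label{color}
f_i(x,z)=\rho_i(x)\,\iota(\gamma^{-1}z)\quad\text{for }x\in\gamma\Omega_i,\qquad f_i(x,z)=0\quad\text{for }x\notin V_i.
\end{equation}
These are bounded, continuous, $B$-invariant functions on $V\times Z$. For each $x\in V$, at least one of them is injective in $z$.

Let $f_2$ be the zero section of $L$ over $V$. Over the $j$th handle set
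$$
f_i(u,w,z)=|u|\,f_i(u/|u|,w,z)\quad(i=0,1),\qquad f_2(u,w,z)=(1-|u|)\,\chi_j(z),
$$
where the first expression is $0$ for $u=0$. These formulas are $C_j$-equivariant and agree with the previous ones for $|u|=1$. Hence they extend to a continuous equivariant map $(f_0,f_1,f_2)\colon W\times Z\to\R\oplus\R\oplus L$ over $W$. On a handle, $(f_0,f_1)$ is injective in $z$ if $u\ne0$, and $f_2$ is injective in $z$ if $u=0$. Pulling back to $X$ gives the required embedding.
\end{proof}

\section{Invariant Cantor sets in Euclidean spaces}
From now on we work with the following data.
\begin{itemize}
\item[(A)] $\Gamma$ is an infinite group with a finite symmetric generating set $S$ and word length $|\gamma|$. It acts properly on $X=\R^k$, and the points with trivial stabilizer are dense.
\item[(B)] $\Gamma$ acts continuously on a totally disconnected compact metrizable space $Z$, preserving a probability measure $\mu$, and this action is essentially free.
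\item[(C)] $Z$ has a fiberwise embedding $f\colon X\times Z\to E$ of rank $l\ge1$ over $X$.
\end{itemize}
Note that $\mu$ has no atoms, as $\Gamma$ is infinite. This section is devoted to the proof of the next statement.

\begin{prop}\label{model}
Let $q=k+l+2$. There is an action of $\Gamma$ on $\R^q$ by homeomorphisms which contains $Z$ as an invariant subset, and there is a dense set $P\subset\R^q$, disjoint from $Z$, such that every $p\in P$ has the following properties.
\begin{itemize}
\item[(i)] $\gamma p\to\infty$ as $|\gamma|\to\infty$.
\item[(ii)] If $z\in Z$ has trivial stabilizer, then $p$ is joined to $z$ by a path $I$ whose translates $\gamma I$, $\gamma\in\Gamma$, are pairwise disjoint.
\end{itemize}
\end{prop}

First we normalize the coordinates on $X$. Choose radii $0=R_0<R_1<\dots$ tending to infinity such that each $s\in S$ maps the closed ball of radius $R_j$ into the ball of radius $R_{j+1}$. After conjugating by a radial homeomorphism that takes $R_j$ to $j$, we have
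\begin{equation}\label{radial}
\bigl||sx|-|x|\bigr|\le2\qquad(s\in S,\ x\in X).
\end{equation}

Next we straighten the embedding $f$ by Klee's trick \cite{Klee}. Put $Y=\R^{l+1}$, and identify $Z$ with a subset of the last coordinate axis of $Y$ by an embedding $\iota\colon Z\to\R$.

\begin{lem}\label{klee}
There is an action of $\Gamma$ on $X\times Y$ of the form $\gamma(x,v)=(\gamma x,\varphi(\gamma,x,v))$, with $\varphi$ continuous, such that $\varphi(\gamma,x,z)=\gamma z$ for all $x\in X$ and $z\in Z$.
\end{lem}
\begin{proof}
Forgetting the action, write $E=X\times\R^l$ and $f(x,z)=(x,f_x(z))$. As $Z$ is compact, $f$ is a closed embedding. Tietze's theorem gives continuous maps $a\colon E\to\R$ and $b\colon X\times\R\to\R^l$ with $a(f(x,z))=\iota(z)$ and $b(x,\iota(z))=f_x(z)$. The shear $(x,e,w)\mapsto(x,e,w+a(x,e))$, followed by the shear $(x,e,w)\mapsto(x,e-b(x,w),w)$, is a homeomorphism $E\times\R\to X\times Y$ over $X$. It takes $(f(x,z),0)$ to $(x,z)$. Use it to transport the action on $E\times\R$ which is trivial on $\R$.
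\end{proof}

The invariant set $X\times Z$ carries no finite invariant measure. To obtain one, we multiply by $\R$ and let the action on $X\times\R$ degenerate, near $Z$, to an action with a fixed point.

Let $\sigma\colon X\cup\{\infty\}\to S^k\subset X\times\R$ be the inverse stereographic projection,
$$
\sigma(\xi)=\frac{(2\xi,\,1-|\xi|^2)}{1+|\xi|^2}.
$$
The \emph{cone action} of $\Gamma$ on $\R^{k+1}$ is given by $\gamma*r\sigma(\xi)=r\sigma(\gamma\xi)$, where $r\ge0$ and $\gamma\infty=\infty$. It is continuous and fixes the origin.

For $\lambda\ge1$ and $(x,t)\in X\times\R$, $(x,t)\ne0$, define $r>0$ and $\xi\in X\cup\{\infty\}$ by
\begin{equation}\label{polar}
(x/\lambda,t)=r\,\sigma\Bigl(\frac{\xi}{2r\lambda}\Bigr),\qquad\text{that is,}\qquad r=\sqrt{t^2+|x|^2/\lambda^2},\quad \xi=\frac{2r}{r+t}\,x,
\end{equation}
with $\xi=\infty$ if $r+t=0$. Set $\Phi_\lambda(x,t)=r\sigma(\xi)$ and $\Phi_\lambda(0)=0$. This is a linear isomorphism followed by a homeomorphism of each sphere centered at the origin. So $\Phi_\lambda\colon X\times\R\to\R^{k+1}$ is a homeomorphism, and both $\Phi_\lambda$ and its inverse are jointly continuous in $\lambda$ and the point.

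\begin{lem}\label{cone}
Suppose that $\lambda_i\to\infty$, $\lambda_i'/\lambda_i\to1$ and $\Phi_{\lambda_i}(x_i,t_i)\to y$. Then $\Phi_{\lambda'_i}(sx_i,t_i)\to s*y$ for every $s\in S$.
\end{lem}
\begin{proof}
Let $r_i,\xi_i$ and $r_i',\xi_i'$ be the quantities \eqref{polar} for the two sequences, and let $r=|y|$. Then $r_i\to r$. Since $|x_i|/\lambda_i$ is bounded, \eqref{radial} gives $r_i'\to r$ as well. This settles the case $r=0$, so let $r>0$.

We claim that for $x\in X$,
\begin{equation}\label{iff}
\xi_i\to x\quad\text{if and only if}\quad(x_i,t_i)\to(x,r).
\end{equation}
The ``if'' part is clear from \eqref{polar}. Conversely, if $\xi_i\to x$, then $\xi_i/(2r_i\lambda_i)\to0$. The first equation of \eqref{polar} gives $t_i/r_i\to1$, and the last one then gives $x_i\to x$. The claim holds in the same way for the second sequence, and for all subsequences.

If $y=r\sigma(x)$ with $x\in X$, two applications of \eqref{iff} show that $\xi_i'\to sx$. If $y=r\sigma(\infty)$, then $\xi_i'\to\infty$. Indeed, along a subsequence with $\xi_i'\to x'\in X$, \eqref{iff} would give $\xi_i\to s^{-1}x'\in X$.
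\end{proof}

\begin{proof}[Proof of Proposition \ref{model}]
Let $K_1\subset K_2\subset\dots$ be compact sets whose union is the invariant open set $X\times(Y\setminus Z)$. Choose inductively a strictly decreasing sequence $\varepsilon_j\to0$ satisfying two conditions.
\begin{itemize}
\item[(a)] If $j\ge2$, $s\in S$, $|x|\le j^2$, $z\in Z$ and $|v-z|<\varepsilon_j$, then $|\varphi(s,x,v)-sz|<\varepsilon_{j-1}$.
\item[(b)] If $(x,v)\in\Gamma K_j$ and $|x|\le j^2$, then $\dist(v,Z)\ge\varepsilon_j$.
\end{itemize}
Condition (a) can be met by uniform continuity on compact sets. Condition (b) can be met because, by properness, only finitely many translates of $K_j$ contain a point with $|x|\le j^2$, and they are compact and disjoint from $X\times Z$.

Let $\lambda\colon Y\setminus Z\to[1,\infty)$ be the function of $\dist(v,Z)$ which equals $j$ at $\varepsilon_j$, is linear between these values, and equals $1$ beyond $\varepsilon_1$. Thus $\lambda(v)>j$ if and only if $\dist(v,Z)<\varepsilon_j$. The map
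$$
\Psi\colon X\times\R\times(Y\setminus Z)\to\R^{k+1}\times(Y\setminus Z),\qquad\Psi(x,t,v)=(\Phi_{\lambda(v)}(x,t),v),
$$
is a homeomorphism. We let $\Gamma$ act on $\R^q=\R^{k+1}\times Y$ by
$$
\gamma\,\Psi(x,t,v)=\Psi(\gamma x,t,\varphi(\gamma,x,v))\quad(v\notin Z),\qquad\gamma(y,z)=(\gamma*y,\gamma z)\quad(z\in Z).
$$
This is an action by bijections, and $\{0\}\times Z$ is an invariant copy of $Z$.

To prove continuity, it is enough to consider $s\in S$ and a sequence $\Psi(x_i,t_i,v_i)$ converging to a point $(y,z)$ with $z\in Z$. Put $v_i'=\varphi(s,x_i,v_i)$, $\lambda_i=\lambda(v_i)$ and $\lambda_i'=\lambda(v_i')$. Then $\lambda_i\to\infty$, and $|x_i|=O(\lambda_i)$ by \eqref{polar}. Let $j_i$ be the integer with $j_i<\lambda_i\le j_i+1$. For large $i$ we have $|x_i|\le j_i^2$. Applying (a) to a point of $Z$ nearest to $v_i$, we find that $v_i'\to sz$ and $\lambda_i'\ge\lambda_i-2$. Consequently $\lambda_i'\to\infty$, and $|sx_i|=O(\lambda_i')$ by \eqref{radial}. The same argument, applied to $s^{-1}$ and $(sx_i,v_i')$, now gives $\lambda_i\ge\lambda_i'-2$. So $\lambda'_i/\lambda_i\to1$, and Lemma \ref{cone} shows that $\Psi(sx_i,t_i,v_i')\to(s*y,sz)$, as required.

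Let $P$ consist of the points $p=\Psi(x,t,v)$ for which $x$ has trivial stabilizer and $v$ is not on the last coordinate axis. This set is dense. Fix such a point, and choose $J$ with $(x,v)\in K_J$. Write $\gamma(x,v)=(x',v')$. If $j<\lambda(v')\le j+1$ with $j\ge J$, then $|x'|>j^2$ by (b). Therefore
$$
\lambda(v')\le\max\bigl(J,\,|x'|^{1/2}+1\bigr).
$$
Since $|\gamma p|\ge|x'|/\lambda(v')$, and $|x'|\to\infty$ as $|\gamma|\to\infty$, we obtain (i).

For (ii), take the path $\tau\mapsto\Psi(x,(1-\tau)t,(1-\tau)v+\tau z)$, $0\le\tau<1$. By \eqref{polar} it tends to $(0,z)$ as $\tau\to1$, and we add this endpoint. Apart from its endpoint, the translate of the path by $\gamma$ lies in $\Psi(\{\gamma x\}\times\R\times(Y\setminus Z))$. The points $\gamma x$ are distinct, and so are the endpoints $(0,\gamma z)$.
\end{proof}

\section{Spreading the measure over the sphere}
Let $d=q+1$. Extend the action of Proposition \ref{model} to $\R^d=\R^q\times\R$, trivially on the last factor, and then to $S^d=\R^d\cup\{\infty\}$. We identify $Z$ with $Z\times\{0\}$. From now on $\dist$ denotes the chordal metric of $S^d$, which is at most twice the Euclidean metric on $\R^d$. Fix a point $z_0$ in the support of $\mu$ whose stabilizer is trivial.

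The next lemma moves $z_0$ to any prescribed place, while changing the action and the measure very little.

\begin{lem}\label{closing}
For every nonempty open set $U\subset S^d$ and every $\delta>0$ there is a homeomorphism $g$ of $S^d$, fixing $\infty$, such that
\begin{itemize}
\item[(i)] $\dist(gsy,sgy)<\delta$ for all $s\in S$ and $y\in S^d$;
\item[(ii)] $\mu\{z\in Z:gz\ne z\}<\delta$;
\item[(iii)] $gz_0\in U$.
\end{itemize}
\end{lem}
\begin{proof}
Choose $(p,t_0)\in U$ with $p\in P$, and a path $I$ from $p$ to $z_0$ as in Proposition \ref{model}(ii). Let $\Delta$ be an open neighborhood of $\infty$ of diameter less than $\delta/2$, and take $T>\max(0,t_0)$ such that $\R^q\times\{T\}\subset\Delta$. We shall define $g=g_2g_1$, where $g_1$ lifts $z_0$ to $(z_0,T)$, and $g_2$ drags this point to $(p,t_0)$.

We construct $g_2$ first. The set
$$
Q=(\{p\}\times[t_0,T])\cup(I\times\{T\})
$$
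is compact and connected, it misses $Z$, and its translates are pairwise disjoint. By Proposition \ref{model}(i), there is an integer $R$ such that $\gamma Q\subset\Delta$ whenever $|\gamma|\ge R$. Choose a connected open neighborhood $O$ of $Q$, disjoint from $Z$, so small that the sets $\gamma O$ with $|\gamma|\le R+1$ are pairwise disjoint, and those with $|\gamma|\in\{R,R+1\}$ lie in $\Delta$. Let $g_0$ be a homeomorphism with compact support in $O$ that takes $(z_0,T)$ to $(p,t_0)$, and put
$$
g_2=\prod_{|\gamma|\le R}\gamma g_0\gamma^{-1}.
$$
The factors have disjoint supports, and $g_2$ fixes $Z$ pointwise. For $s\in S$, the conjugate $sg_2s^{-1}$ is the corresponding product over the set $\{s\gamma:|\gamma|\le R\}$. The two index sets differ only in elements of length $R$ or $R+1$. Hence $g_2$ and $sg_2s^{-1}$ agree outside some of the sets $\gamma O\subset\Delta$, and both maps preserve each of these sets. It follows that
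\begin{equation}\label{g2}
\dist(g_2sy,sg_2y)<\delta/2\qquad(s\in S,\ y\in S^d).
\end{equation}

Choose $\eta>0$ such that $\dist(y,y')\le2\eta$ implies $\dist(g_2y,g_2y')<\delta/2$, and an integer $M\ge T/\eta$. As $z_0$ has trivial stabilizer and $\mu$ has no atoms, $z_0$ has a neighborhood $O'$ in $\R^q$ whose translates $\gamma O'$, $|\gamma|\le M$, are pairwise disjoint and have total $\mu$-measure less than $\delta$. Take a continuous function $\rho\colon\R^q\to[0,1]$ with compact support in $O'$ and $\rho(z_0)=1$. Set
$$
w(\gamma)=T\max\Bigl(0,\,1-\frac{|\gamma|}{M}\Bigr),\qquad\theta(x)=\sum_{\gamma\in\Gamma}w(\gamma)\,\rho(\gamma^{-1}x)\quad(x\in\R^q).
$$
Then $\theta(z_0)=T$, and
$$
\theta(sx)-\theta(x)=\sum_{|\gamma|\le M}\bigl(w(s\gamma)-w(\gamma)\bigr)\rho(\gamma^{-1}x).
$$
At most one term of this sum is nonzero, so $|\theta(sx)-\theta(x)|\le T/M\le\eta$. Define $g_1(x,t)=(x,t+\theta(x))$ and $g_1(\infty)=\infty$. Then $\dist(g_1sy,sg_1y)\le2\eta$ for all $y$. Together with \eqref{g2}, this gives
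$$
\dist(g_2g_1sy,sg_2g_1y)\le\dist(g_2g_1sy,g_2sg_1y)+\dist(g_2sg_1y,sg_2g_1y)<\delta,
$$
which is (i). A point $z\in Z$ with $\theta(z)=0$ is fixed by both $g_1$ and $g_2$, which proves (ii). Finally, $gz_0=g_2(z_0,T)=(p,t_0)\in U$.
\end{proof}

The measure that we construct will be converted to Lebesgue measure by the following classical result.

\begin{thm}[Oxtoby and Ulam \cite{OU}; see also \cite{Fathi}]\label{ou}
If a Borel probability measure on $S^d$ has no atoms and is positive on every nonempty open set, then some homeomorphism of $S^d$ takes it to the normalized Lebesgue measure.
\end{thm}

\begin{prop}\label{realize}
Under the assumptions (A), (B) and (C), the action of $\Gamma$ on $(Z,\mu)$ is isomorphic to an action on $S^d$ by homeomorphisms preserving the normalized Lebesgue measure, for every $d\ge k+l+3$.
\end{prop}
\begin{proof}
After adding a trivial summand to $E$, we may assume that $d=k+l+3=q+1$. Let $U_1,U_2,\dots$ be a base of the topology of $S^d$ consisting of nonempty sets. We define homeomorphisms $h_i$ and numbers $a_i>0$ inductively, starting from $h_0=\mathrm{id}$ and $a_0=1$.

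Given $h_{i-1}$, apply Lemma \ref{closing} to $U=h_{i-1}^{-1}(U_i)$ and a number $\delta\le2^{-i}\min(a_0,\dots,a_{i-1})$ so small that $h_{i-1}$ takes points at distance less than $\delta$ to points at distance less than $2^{-i}$. Call the resulting homeomorphism $G_i$, and put
$$
h_i=h_{i-1}G_i,\qquad N_i=\{z\in Z:G_iz\ne z\},\qquad D_i=\{z\in Z:h_iz\in U_i\},\qquad a_i=\mu(D_i).
$$
The set $D_i$ is a neighborhood of $z_0$ in $Z$, so $a_i>0$.

Consider the conjugate actions $\alpha_i(\gamma)=h_i\gamma h_i^{-1}$. By Lemma \ref{closing}(i), $G_isG_i^{-1}$ is uniformly within $\delta$ of $s$. Hence $\alpha_i(s)$ is uniformly within $2^{-i}$ of $\alpha_{i-1}(s)$ for every $s\in S$. The maps $\alpha_i(s)$ therefore converge uniformly to continuous maps $\beta(s)$. Composition is continuous for uniform convergence on a compact space, so the $\beta(s)$ satisfy all relations of $\Gamma$, including $\beta(s)\beta(s^{-1})=\mathrm{id}$. They define an action $\beta$ of $\Gamma$ on $S^d$ by homeomorphisms.

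Since $\sum_i\mu(N_i)<\infty$, there is an invariant Borel set $Z'\subset Z$ of full measure each of whose points lies in only finitely many $N_i$. For $z\in Z'$, the sequence $h_iz$ is eventually constant. Denote its final value by $e(z)$. The map $e\colon Z'\to S^d$ is Borel, and it is injective because every $h_i$ is. For $s\in S$ and all large $i$, we have $\alpha_i(s)e(z)=h_i(sz)=e(sz)$. Thus
$$
\beta(s)\,e(z)=e(sz)\qquad(z\in Z').
$$
It follows that $\nu=e_*\mu$ is a $\beta$-invariant probability measure without atoms, and that $e$ is an isomorphism between the measured actions on $(Z,\mu)$ and $(S^d,\nu)$.

If $z\in Z'\cap D_j$ lies in no $N_i$ with $i>j$, then $e(z)=h_jz\in U_j$. Hence
$$
\nu(U_j)\ge a_j-\sum_{i>j}\mu(N_i)\ge a_j-\sum_{i>j}2^{-i}a_j>0.
$$
So $\nu$ is positive on all nonempty open sets. Conjugating $\beta$ by the homeomorphism of Theorem \ref{ou} completes the proof.
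\end{proof}

Both theorems of the introduction now follow.

\begin{proof}[Proof of Theorem \ref{main}]
By Propositions \ref{base} and \ref{fiber}, any free measured action of $B(m,n)$ has a model satisfying (A), (B) and (C) with $k=5$ and $l=4$. Proposition \ref{realize} realizes it on $S^d$ for every $d\ge12$. For the last assertion, take the Bernoulli shift on $[0,1]^{B(m,n)}$. It is ergodic and essentially free, so its realization is an ergodic and faithful action.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tf}]
Let $\Gamma$ be the group. As in Proposition \ref{fiber}, a Stone space gives a model $(Z,\mu)$ of the measured action satisfying (B). The manifold $\R^k/\Gamma$ has covering dimension $k$, so it can be covered by $k+1$ open sets, each of which is a disjoint union of evenly covered open sets. Formula \eqref{color}, with $i=0,\dots,k$, gives a fiberwise embedding of $Z$ into the trivial bundle of rank $k+1$ over $\R^k$. Now apply Proposition \ref{realize} with $l=k+1$.
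\end{proof}

\end{document}
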